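\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{Achiral Lefschetz pencils on homotopy 4--spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed oriented 4--manifolds with $b_2=0$ admit an achiral Lefschetz pencil, and which admit a smooth map to $S^2$ with finitely many critical points. A homotopy 4--sphere has such a pencil only if it is standard, and it has such a map if and only if the complement of a point is the standard $\R^4$. Granting the recently announced exotic 4--spheres, it follows that there are closed simply connected 4--manifolds with neither structure.
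\end{abstract}
\maketitle

\section{Introduction}

A Lefschetz pencil describes a 4--manifold as a family of surfaces parametrized by $S^2$, with holomorphic local models at finitely many base points and critical points. Donaldson \cite{Do} constructed such pencils on all closed symplectic 4--manifolds. A pencil is called \emph{achiral} if its local models may have either orientation, and this takes one well beyond the symplectic category. For instance, Matsumoto \cite{Mat} found an achiral Lefschetz fibration on $S^4$. Etnyre and Fuller \cite{EF} showed that every closed oriented 4--manifold acquires one after surgery on a circle, and Gay and Kirby \cite{GK} showed that the surgery can be omitted if circles of fold singularities are allowed.

Much less is known about obstructions. Gompf and Stipsicz \cite[Section 8.4]{GS} proved an inequality which excludes $\#_m S^1\times S^3$ for $m\geq 2$. It says nothing when the first Betti number vanishes, and their discussion leaves the following question open (see also \cite{EF}).

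\begin{question}\label{qpencil}
Does every closed simply connected 4--manifold admit an achiral Lefschetz pencil?
\end{question}

One can ask for less by dropping the local models altogether. Smooth maps with finitely many critical points were studied by Andrica and Funar \cite{AF}, and Funar \cite{Fu} showed that they too are obstructed on 4--manifolds with $b_2=0$ and large $b_1$. Again the simply connected case is untouched.

\begin{question}\label{qfinite}
Does every closed simply connected 4--manifold admit a smooth map to a surface with finitely many critical points?
\end{question}

We will solve both existence problems, for maps to $S^2$, for all closed oriented 4--manifolds with $b_2=0$. Those with an achiral Lefschetz pencil are exactly the products $S^1\times L(n,1)$ and the spins of the lens spaces $L(n,1)$. Allowing arbitrary isolated critical points enlarges this list in two ways. It adds a family of non-spin manifolds, obtained by surgery on the unknotted torus in $S^4$, and it allows connected sum with any homotopy 4--sphere that is invertible under connected sum.

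In particular, the only homotopy 4--sphere with an achiral Lefschetz pencil is $S^4$, and a homotopy 4--sphere has a map as in Question \ref{qfinite} exactly when it is invertible. These results are unconditional. Exotic 4--spheres have recently been announced by OpenAI \cite{Op} and by Alp\"oge and Claude \cite{AC}; see \cite{AP} and \cite{Wa} for accounts. Either announcement then gives a negative answer to Question \ref{qpencil}, and the first gives a negative answer to Question \ref{qfinite} as well. We have not verified the announced results, and they enter only in Corollary \ref{exotic}.

Several ingredients have close predecessors. The Euler class computation that bounds the genus is of the kind used in \cite{GS} and \cite{Fu}. Torus fibrations with a positive and a negative Lefschetz critical point were analyzed by Matsumoto \cite{Mat} and Iwase \cite{Iw1}. Our neighborhoods of critical points follow King \cite{Ki} and Funar \cite{Fu}. What we add is that, when $b_2=0$, no choice of base points or of isolated critical points leads beyond the list above. The critical points need not be analytic, or even smoothly equivalent to cones.

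\subsection{Organization}
Section \ref{basics} fixes definitions and collects what we need about the unknotted torus. Section \ref{local} describes a smooth map near an isolated critical point, and Section \ref{examples} constructs the fibrations on our list. In Section \ref{class} we prove that the list is complete and apply this to homotopy spheres.

\section{The basics}\label{basics}

Manifolds and maps are smooth, and $X$ denotes a closed, connected, oriented 4--manifold. Corners are rounded without comment. We use Cerf's theorem \cite{Ce} that every diffeomorphism of $S^3$ extends over $B^4$. Thus removing a 4--ball and gluing in another does not change a manifold.

\subsection{Pencils}

\begin{definition}
A \emph{singular pencil} on $X$ consists of a finite set $B$ of \emph{base points} and a map $f\co X\setminus B\to S^2$ with finitely many critical points. Near each base point we require $f(z_1,z_2)=[z_1:z_2]$ in complex coordinates of either orientation. If $B$ is empty we call $f$ a \emph{singular fibration}. The pencil is an \emph{achiral Lefschetz pencil} if near each critical point $f(z_1,z_2)=z_1z_2$, again in coordinates of either orientation.
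\end{definition}

We allow $B=\emptyset$ throughout, so statements excluding pencils also exclude fibrations. Blowing up each base point in its own coordinates turns a singular pencil into a singular fibration with the same critical points. The exceptional spheres are disjoint sections of square $\pm1$.

\subsection{Invertible homotopy spheres}

A homotopy 4--sphere $\Sigma$ is \emph{invertible} if $\Sigma\#\Sigma'\cong S^4$ for some $\Sigma'$. Connected sums of invertible spheres are invertible. If a compact 4--manifold $N\subset\R^4$ has boundary $S^3$, then $N\cup B^4$ is invertible: an inverse is obtained by capping off the complement of $N$ in $S^4$. By Mazur's infinite repetition argument \cite{Maz}, $\Sigma$ is invertible if and only if $\Sigma\setminus\{pt\}$ is diffeomorphic to $\R^4$.

\subsection{The unknotted torus}\label{torus}

Give $T^2\times D^2$ coordinates $(x,y,z)$, with $x,y\in\R/2\pi\Z$ and $z\in D^2\subset\C$. Let $a,b,s\in H_1(T^2\times\partial D^2)$ be the classes of the three coordinate circles, in that order. The circle $S^1\times\{0\}\times\{0\}$ has two framings. Let $W$ be the result of surgery on it with the product framing, and let $W'$ be the result with the other framing. The map $(x,y,z)\mapsto(x,y,e^{ix}z)$ exchanges the framings. It therefore induces a diffeomorphism
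\begin{equation}\label{twist}
W'\longrightarrow W,\qquad a\mapsto a+s,\quad b\mapsto b,\quad s\mapsto s .
\end{equation}

Write $S^3=H_1\cup H_2$ as a union of solid tori, and identify $T^2\times D^2$ with $S^1\times H_1$. Our surgery turns $S^1\times S^3$ into $S^4$, and $S^1\times H_2$ becomes a tubular neighborhood of the spin of the unknot. So $W$ is the exterior of the unknotted torus. Its meridian is $b$, and its standard longitudes are $a$ and $s$.

A filling of $W$ by $T^2\times D^2$ is determined by the class of the curve that bounds the disk factor \cite[Section 8.3]{GS}. We write $M(k,l,n)$ for the filling along a primitive class $ka+ls+nb$. Its first homology is $\Z/n$. For $n\geq1$ put
\[ L_n=M(0,1,n),\qquad L_n'=M(1,1,n). \]
These manifolds were studied by Pao \cite{Pao}. The first is obtained by surgery on $S^1\times\{pt\}\subset S^1\times L(n,1)$, so it is the spin of $L(n,1)$. In particular $L_1=S^4$.

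\begin{proposition}[\cite{Mo}, \cite{Iw2}]\label{list}
Let $k,l$ be coprime and let $n\neq0$. Then $M(k,l,n)$ is diffeomorphic to $L_{|n|}$ if $kl$ is even, and to $L'_{|n|}$ if $kl$ is odd. Every $L_n$ is spin. For odd $n$ we have $L_n'\cong L_n$, and for even $n$ the manifold $L_n'$ is not spin.
\end{proposition}

\begin{proof}
Montesinos \cite{Mo} proved that a diffeomorphism of $\partial W$ extends over $W$ if its matrix in the basis $(a,s,b)$ is
$\left(\begin{smallmatrix}G&*\\0&1\end{smallmatrix}\right)$,
where $G\in SL(2,\Z)$ has even entry sum. After changing the sign of the filling class we may assume $n>0$.

We normalize $(k,l)$ as in the proof of \cite[Theorem 5.2]{La}. If $k$ and $l$ are odd, any $G\in SL(2,\Z)$ taking $(1,1)$ to $(k,l)$ has even entry sum. Otherwise $k+l$ is odd. Choose $G$ with second column $(k,l)$, and add the second column to the first if this is needed to make the sum even. This proves the first assertion.

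For odd $n$, the map $b\mapsto b+a$ gives $L_n'\cong M(1+n,1,n)\cong L_n$. Finally, $M(k,l,n)$ is spin if and only if $n$ is odd or $kl$ is even, by \cite{Iw2} (see \cite[Proposition 2.2]{La}).
\end{proof}

We will recognize $W$ and $W'$ inside a fibration as follows. Split $T^2$ into two annuli $A$ and $A'$, where $A$ has core $S^1\times\{0\}$. The projection of $\partial(A\times D^2)$ to $D^2$ defines the open book on $S^1\times S^2$ with page $A$ and trivial monodromy.

\begin{lemma}\label{twin}
Let $V\cong S^2\times D^2$, and fix any identification $\partial V=\partial(A\times D^2)$. Let $V^+$ be obtained by attaching a 2--handle to $V$ along one binding component, with the page framing. Then $V\cup(A'\times D^2)$ is diffeomorphic, relative to its boundary, to $W$ if the intersection form of $V^+$ is even, and to $W'$ if it is odd.
\end{lemma}

\begin{proof}
Surgery on $S^2\times\{0\}\subset V$ gives $S^1\times B^3$. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{Gl}, so the result is $A\times D^2$ relative to the boundary. The dual circle generates the fundamental group, and hence is isotopic to the core of $A\times\{0\}$. Thus $V$ is obtained from $A\times D^2$ by surgery on this core.

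The group $H_2(V^+)$ is generated by the belt sphere of the surgery, which has square zero, and a sphere passing once over the new handle. The second sphere has even square exactly when the surgery used the product framing.
\end{proof}

\section{Isolated critical points}\label{local}

In this section $f$ maps a neighborhood of $p\in\R^4$ to $\C$, with $f(p)=0$ and with no critical point other than possibly $p$. Let $D_\delta\subset\C$ be the closed disk of radius $\delta$ about $0$.

\begin{definition}
An \emph{adapted neighborhood} of $p$ is a compact neighborhood $N$, a manifold with corners, with $f(N)\subset D_\delta$ and $\partial N=\partial_hN\cup\partial_vN$. We require that $\partial_vN=N\cap f^{-1}(\partial D_\delta)$, and that $f$ restricts to fiber bundles $\partial_vN\to\partial D_\delta$ and $\partial_hN\to D_\delta$, the latter with nonempty fiber.
\end{definition}

Thus $f$ defines an open book on $\partial N$, with page $P=N\cap f^{-1}(\delta)$. The zero set of a smooth map can be complicated, so we include a proof that such neighborhoods exist (compare \cite{Ki} and \cite{Fu}).

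\begin{proposition}\label{adapted}
The point $p$ has arbitrarily small adapted neighborhoods with boundary $S^3$.
\end{proposition}

\begin{proof}
Let $Z=f^{-1}(0)$. By Sard's theorem there is a small closed ball $U$ about $p$ whose boundary is transverse to the surface $Z\setminus\{p\}$. We first show that $S=(Z\cap U)\setminus\{p\}$ has finite type.

For small $\delta_0$, the map $f|_{\partial U}$ is a submersion over $D_{\delta_0}$. So the sets $U_\delta=U\cap f^{-1}(D_\delta)$, for $0<\delta\leq\delta_0$, are compact manifolds with corners. By Ehresmann's theorem $U_{\delta_0}\setminus Z\to D_{\delta_0}\setminus\{0\}$ is a fiber bundle. Hence all inclusions between the $U_\delta$ are homotopy equivalences.

The intersection of the $U_\delta$ is $Z\cap U$. By continuity of \v{C}ech cohomology,
\[ H_c^*(S;\Z/2)\cong \check H^*(Z\cap U,p;\Z/2) \]
is finite dimensional. Since $\partial S$ is compact, Poincar\'e duality shows that $H_*(S;\Z/2)$ is finite dimensional too. Therefore $S$ is a compact surface with finitely many interior points removed. In particular it has finitely many ends, each an annulus converging to $p$. (At this stage there might be no ends.)

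Choose a smooth positive function on $S$ that tends to zero along the ends and has no critical points far out on them. Extend it by a partition of unity to a smooth positive function $u$ on $U\setminus\{p\}$ that tends to zero at $p$, and set $u(p)=0$. For small $t_1$ the set $\{u\leq t_1\}$ lies in the interior of $U$, and $(u,f)$ is a submersion to $\R\times\C$ at all points of $Z\cap\{0<u\leq t_1\}$.

Choose $t_1>t_2>\cdots$ tending to zero. By compactness there are $\delta_1>\delta_2>\cdots$ tending to zero such that $(u,f)$ is a submersion on
\[ \{t_{i+1}\leq u\leq t_i,\ |f|\leq\delta_i\}. \]
Put $N_i=\{u\leq t_i,\ |f|\leq\delta_i\}$, with $\partial_hN_i=N_i\cap\{u=t_i\}$. These sets form a neighborhood basis at $p$. By Ehresmann's theorem they satisfy the definition of an adapted neighborhood, except that $\partial_hN_i$ might be empty.

The same theorem shows that lowering $t_i$ to $t_{i+1}$ removes a collar of $\partial_h$, and that then lowering $\delta_i$ to $\delta_{i+1}$ removes a collar of $\partial_v$. So $N_i$ is $N_{i+1}$ with a boundary collar attached, and $N_1\setminus\{p\}$ is homeomorphic to $\partial N_1\times[0,\infty)$. Now $p$ also has arbitrarily small punctured neighborhoods that are connected and simply connected. Hence $\partial N_1$ is connected and simply connected, and by Perelman's theorem \cite{MT} it is $S^3$. Since $S^3$ does not fiber over the circle, $\partial_hN_1$ is nonempty.
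\end{proof}

We only use adapted neighborhoods with boundary $S^3$. Their pages are connected, and they are contractible because they lie in $\R^4$. Whether they must be balls is the smooth Schoenflies problem, which leads to the following definition.

\begin{definition}
A critical point is \emph{tame} if it has arbitrarily small adapted neighborhoods diffeomorphic to $B^4$. A singular pencil is \emph{tame} if all its critical points are.
\end{definition}

Lefschetz critical points of either orientation are tame. Moreover, every open book on $S^3$ arises from a map with an adapted neighborhood diffeomorphic to $B^4$, by the usual cone construction (compare \cite{Lo}). Choose $g\co S^3\to\C$ vanishing transversely along the binding, with $g/|g|$ the given fibration. Then $r\xi\mapsto e^{-1/r}g(\xi)$, for $\xi\in S^3$, is smooth on $\R^4$ and is a submersion away from the origin. It has arbitrarily small star-shaped adapted neighborhoods, which carry the given open book.

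If two adapted neighborhoods have isomorphic open books, then one can be substituted for the other in a singular pencil. Indeed, both maps are submersions near the boundary. They glue smoothly if we use collars along which the map is constant at $\partial_h$ and radial at $\partial_v$.

\begin{corollary}\label{reduce}
If $X$ has a singular pencil, then $X\cong X_0\#\Sigma$, where $\Sigma$ is invertible and $X_0$ has a tame singular pencil. Any manifold with a tame singular pencil has one in which no critical point has a disk as its page, and every critical point with an annular page is a Lefschetz critical point of one orientation or the other.
\end{corollary}

\begin{proof}
Choose disjoint adapted neighborhoods $N_i$ of the critical points, each inside a chart, and replace each by the cone model for its open book. If $X_0$ is the result, then $X$ is the connected sum of $X_0$ with the invertible spheres $N_i\cup B^4$.

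An open book with disk page is that of a regular point. An open book on $S^3$ with annular page has a single positive or negative Dehn twist as its monodromy, so it is that of a Lefschetz critical point. Substituting these models in a tame pencil exchanges one ball for another.
\end{proof}

\section{Torus fibrations}\label{examples}

The circle bundle $L(n,1)\to S^2$ makes $S^1\times L(n,1)$ a torus bundle over $S^2$. We now construct the remaining examples. The first construction is Matsumoto's \cite{Mat}; see also \cite{Iw1}.

\begin{lemma}\label{pieces}
The projection $T^2\times\partial D^2\to\partial D^2$ extends to
\begin{enumerate}
\item an achiral Lefschetz fibration $W'\to D^2$ with two critical points of opposite orientations, both having the core of $A$ as vanishing cycle;
\item a map $W\to D^2$ with a single critical point, which is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
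(1) Let $V\to D^2$ be the achiral Lefschetz fibration with fiber $A$ and these two vanishing cycles. It is obtained from $A\times D^2=S^1\times B^3$ by attaching 2--handles along two parallel copies of the core, with framings $+1$ and $-1$ relative to the page. Cancelling the 1--handle leaves a $0$--framed unknot, so $V\cong S^2\times D^2$. The boundary monodromy is trivial.

The extra handle of $V^+$ forms a sphere of square $\pm1$ with either of the other two. By Lemma \ref{twin}, the fibration $V\cup(A'\times D^2)$ has total space $W'$.

(2) Consider
\[ g(z_1,z_2)=z_1z_2\,\overline{(z_1+z_2)} . \]
Since $g(\lambda z)=\lambda|\lambda|^2g(z)$ for $\lambda\in\C$, the map $g$ is a submersion wherever $g\neq0$. At a zero other than the origin exactly one factor vanishes, so $g$ is a submersion there too. By homogeneity the origin has arbitrarily small star-shaped adapted neighborhoods, and so is tame. Let $N$ be one of them.

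The binding consists of three Hopf fibers. Each other Hopf fiber meets a page once, so the page is a pair of pants. Near $z_2=0$ we have $g=|z_1|^2z_2+O(|z_2|^2)$, and symmetrically near $z_1=0$. Hence these two binding components form a Hopf link with both page framings zero.

Cap the page with a disk along the component $z_2=0$. This extends $g$ over $V=N\cup(D^2\times D^2)\cong S^2\times D^2$. The boundary is an open book on $S^1\times S^2$ with annular page, so its monodromy is trivial. The manifold $V^+$ is the trace of the $0$--framed Hopf link, whose intersection form is even. Now apply Lemma \ref{twin}.
\end{proof}

\begin{proposition}\label{exist}
For every $n\geq1$, the manifold $L_n$ has an achiral Lefschetz fibration and $L_n'$ has a tame singular fibration.
\end{proposition}

\begin{proof}
The fibration of $T^2\times\partial D^2$ extends as a torus bundle over the filling along any class $s+ka+nb$. Filling $W'$ along $s+nb$ gives $L_n$, by \eqref{twist}. Filling $W$ along $s+a+nb$ gives $L_n'$.
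\end{proof}

An invertible summand can be absorbed into one additional critical point.

\begin{proposition}\label{absorb}
If $X$ has a singular fibration and $\Sigma$ is invertible, then $X\#\Sigma$ has a singular fibration.
\end{proposition}

\begin{proof}
Choose a regular point $q$ of the fibration $f$, and coordinates centered at $q$ and $f(q)$ in which $f(z_1,z_2)=z_1$ for $|z|\leq2$. Since $\Sigma\setminus\{pt\}\cong\R^4$, there is a homeomorphism $h\co X\#\Sigma\to X$ that is a diffeomorphism away from $p=h^{-1}(q)$.

For $j\geq1$ let $\psi_j\co[0,\infty)\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[2^{-j},\infty)$. The function $(\psi_j(|z|)z_1)\circ h$ vanishes near $p$, so it is smooth on the compact set $h^{-1}\{|z|\leq1\}$. Choose $\epsilon_j>0$, with sum $1$, decreasing so quickly that the corresponding weighted sum of these functions converges in $C^\infty$.

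Put $\psi=\sum\epsilon_j\psi_j$. Let $f_1$ equal $\psi(|z|)z_1$ for $|z|\leq1$, and let it equal $f$ elsewhere. Then $f_1\circ h$ is smooth on $X\#\Sigma$. For $0<|z|\leq1$, the Jacobian of $f_1$ with respect to $z_1$ is
\[ \psi(|z|)\Big(\psi(|z|)+\psi'(|z|)\frac{|z_1|^2}{|z|}\Big)>0 . \]
So $p$ is the only new critical point.
\end{proof}

\section{The classification and exotic spheres}\label{class}

We begin by showing that the hypothesis $b_2=0$ leaves very little room for singularities. For a singular pencil with chosen adapted neighborhoods and pages $P_i$, put $\mu=\sum b_1(P_i)$. Let $\widetilde X\to S^2$ be the fibration obtained by blowing up the base points, and let $F$ be its regular fiber.

\begin{lemma}\label{count}
If $b_2(X)=0$, then one of the following holds.
\begin{enumerate}
\item $F$ is a sphere, there are two base points, and $\mu=0$.
\item $F$ is a torus, there are no base points, and $\mu=2-2b_1(X)$.
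\end{enumerate}
\end{lemma}

\begin{proof}
Over a small disk $D$ about a critical value, $\widetilde X$ is the union of adapted neighborhoods and a product $Q\times D$. Here $Q$ is the complement in $F$ of the interiors of the corresponding pages.

Each page is connected and has nonempty boundary, so every component of $F$ meets $Q$. The monodromy about $\partial D$ therefore preserves every component of $F$. These loops generate the fundamental group of the set of regular values, and each adapted neighborhood meets only one component of $F$. As $\widetilde X$ is connected, $F$ is connected. Since the adapted neighborhoods are contractible, the same description gives
\begin{equation}\label{euler}
\chi(\widetilde X)=2\chi(F)+\sum\big(1-\chi(P_i)\big)=2\chi(F)+\mu .
\end{equation}

Let $e_1,\dots,e_m$ be the exceptional spheres, oriented so that $F\cdot e_i=1$, and put $\epsilon_i=e_i\cdot e_i=\pm1$. They form an orthogonal basis of $H_2(\widetilde X;\Q)$, so $[F]=\sum\epsilon_ie_i$. Away from the critical points, the tangent planes to the fibers form an oriented plane bundle. Its Euler class extends over these finitely many points to a class $c\in H^2(\widetilde X)$. This bundle restricts to the tangent bundle of $F$, and to the normal bundle of each section $e_i$. Hence
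\[ \chi(F)=\langle c,[F]\rangle=\sum\epsilon_i\langle c,e_i\rangle=\sum\epsilon_i^2=m . \]
So either $F$ is a sphere and $m=2$, or $F$ is a torus and $m=0$.

Now $\chi(\widetilde X)=2-2b_1(X)+m$. In the first case \eqref{euler} gives $\mu=-2b_1(X)$, which forces $\mu=0$. In the second it gives $\mu=2-2b_1(X)$.
\end{proof}

The next lemma identifies a neighborhood of all the singular fibers.

\begin{lemma}\label{nbhd}
Suppose $b_2(X)=0$. Let $f\co X\to S^2$ be a tame singular fibration with torus fibers and $\mu=2$, in the form given by Corollary \ref{reduce}. If $D\subset S^2$ is a disk containing all critical values in its interior, then $f^{-1}(D)$ is diffeomorphic to $W$ or $W'$, compatibly with the fibrations of the boundaries. If $f$ is an achiral Lefschetz fibration, it is $W'$.
\end{lemma}

\begin{proof}
The monodromy about $\partial D$ is trivial, since $f$ is a bundle over the complementary disk. Either there are two Lefschetz critical points, or there is a single critical point whose page has $b_1=2$.

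Suppose there are two, and perturb $f$ so that they lie in different fibers. An inessential vanishing cycle would give a sphere of square $\pm1$, so both vanishing cycles are essential. Two Dehn twists on essential curves in $T^2$, each taken with either sign, have trivial product only if the curves are isotopic and the signs are opposite. So $f^{-1}(D)$ is the fibration of Lemma \ref{pieces}(1).

Now suppose there is one critical point, with adapted neighborhood $N\cong B^4$ and page $P$. After shrinking $D$ we have $f^{-1}(D)=N\cup(Q\times D)$, where $Q=\overline{F\setminus P}$. Each disk component of $Q$ contributes a 2--handle attached to $N$. Since $\chi(Q)=1$, there is at least one such component $\Delta$. Put $V=N\cup(\Delta\times D)$, so that $\partial V$ is obtained by integral surgery on a knot in $S^3$. The page $P$ is a punctured torus or a pair of pants.

If $P$ is a punctured torus, then $Q=\Delta$ and $\partial V=f^{-1}(\partial D)=T^3$. This is impossible, because $H_1(\partial V)$ is cyclic.

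So $P$ is a pair of pants, and $P\cup\Delta$ is an annulus in $F$. Suppose this annulus is inessential. Then $Q$ has a second disk component $\Delta'$, and $P\cup\Delta\cup\Delta'$ is a disk. The manifold $V\cup(\Delta'\times D)$ has $b_2=2$. Its boundary has an open book with disk page, and so is $S^3$. This contradicts $b_2(X)=0$.

The annulus is therefore essential, and we identify it with $A\subset T^2$. The monodromy of the open book on $\partial V$ is a power of the Dehn twist about the core of $A$. It becomes trivial on $T^2$, so the power is zero and $\partial V=S^1\times S^2$. By Gabai's theorem \cite{Ga}, the only surgery on a knot in $S^3$ that yields $S^1\times S^2$ is $0$--surgery on the unknot. Hence $V\cong S^2\times D^2$, and Lemma \ref{twin} applies to $f^{-1}(D)=V\cup(A'\times D)$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a closed, connected, oriented 4--manifold with $b_2(X)=0$.
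\begin{enumerate}
\item $X$ has an achiral Lefschetz pencil if and only if it is diffeomorphic to $S^1\times L(n,1)$ or $L_n$ for some $n\geq1$.
\item $X$ has a tame singular pencil if and only if it is diffeomorphic to $S^1\times L(n,1)$, $L_n$ or $L_n'$ for some $n\geq1$.
\item $X$ has a singular pencil if and only if it is the connected sum of a manifold in (2) and an invertible homotopy 4--sphere.
\end{enumerate}
In each case the pencil can be chosen to have no base points.
\end{theorem}

\begin{proof}
The fibrations were constructed in Section \ref{examples}. By Corollary \ref{reduce}, necessity in (3) follows from necessity in (2). So let $X$ have a tame singular pencil in the form given by that corollary; an achiral Lefschetz pencil already has this form. Note that $\mu=0$ now means that there are no critical points. We consider the cases of Lemma \ref{count}.

Suppose $F$ is a sphere. Then $\widetilde X$ is an $S^2$--bundle over $S^2$ with two disjoint sections of square $\pm1$. The complement of tubular neighborhoods of these sections is an annulus bundle. The group of diffeomorphisms of an annulus fixing one boundary circle pointwise is contractible \cite{Sm}, so this bundle is a collar on one of its boundary components. Thus it is $S^3\times I$. Blowing down the sections caps it with two balls, and $X\cong S^4=L_1$.

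Suppose $F$ is a torus and $\mu=0$. Then $X$ is a torus bundle over $S^2$, so it is a filling of $T^2\times D^2$ along a class $s+ka+nb$. After a change of basis in the fiber we may take $k=0$ and $n\geq0$. The case $n=0$ gives $T^2\times S^2$, which has $b_2=2$. Hence $X\cong S^1\times L(n,1)$ with $n\geq1$.

In the remaining case $F$ is a torus, $\mu=2$ and $b_1(X)=0$. By Lemma \ref{nbhd}, $X$ is a filling of $W$ or $W'$. The filling class is a section of the boundary fibration, so it has the form $s+ka+nb$. Using \eqref{twist}, we get
\[ X\cong M(k,1,n)\quad\text{or}\quad X\cong M(k,k+1,n), \]
respectively. Here $n\neq0$, because $b_1(X)=0$. By Proposition \ref{list}, $X$ is $L_{|n|}$ or $L'_{|n|}$. For an achiral Lefschetz fibration the second alternative holds, and since $k(k+1)$ is even we obtain $L_{|n|}$.
\end{proof}

\begin{remark}
For even $n$, the manifold $L_n'$ has a map to $S^2$ with one critical point, modeled on a real cubic polynomial. It has no achiral Lefschetz pencil, since it is not spin and every manifold in Theorem \ref{main}(1) is spin.
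\end{remark}

\subsection{Homotopy spheres}

\begin{theorem}\label{spheres}
Let $\Sigma$ be an integral homology 4--sphere.
\begin{enumerate}
\item $\Sigma$ has an achiral Lefschetz pencil or fibration if and only if it is diffeomorphic to $S^4$. The same holds for tame singular pencils.
\item $\Sigma$ has a map to $S^2$ with finitely many critical points if and only if $\Sigma\setminus\{pt\}$ is diffeomorphic to $\R^4$. The same holds for singular pencils.
\end{enumerate}
\end{theorem}

\begin{proof}
The only manifold in Theorem \ref{main}(2) with trivial first homology is $L_1\cong L_1'\cong S^4$.
\end{proof}

\begin{remark}
It follows that the smooth 4--dimensional Schoenflies conjecture is equivalent to the tameness of all isolated critical points of maps $\R^4\to\R^2$. One implication is Proposition \ref{adapted}. For the other, a counterexample to the conjecture gives an invertible exotic sphere. By Theorem \ref{spheres} this sphere has a singular fibration, but no tame one.
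\end{remark}

We end by returning to the questions of the introduction. Let $\mathcal S(X)$ denote the rational $\mathfrak{gl}_2$ skein lasagna module of $X$. All we need is that $\mathcal S(S^4)\cong\Q$ and
\[ \mathcal S(X\#X')\cong\mathcal S(X)\otimes\mathcal S(X'), \]
by Manolescu and Neithalath \cite[Corollary 7.3]{MN}. The result announced in \cite{Op}, as recorded in the proof of \cite[Corollary 1.1]{AP}, provides homotopy 4--spheres for which $\mathcal S$ is infinite dimensional.

\begin{corollary}\label{exotic}
No exotic 4--sphere has an achiral Lefschetz pencil. A homotopy 4--sphere $\Sigma$ with $\dim\mathcal S(\Sigma)\neq1$ has no singular pencil, and every smooth map from it to a surface has infinitely many critical points. In particular, granting the result of \cite{Op}, Questions \ref{qpencil} and \ref{qfinite} both have negative answers.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{spheres}(1). If $\Sigma\#\Sigma'\cong S^4$, then $\mathcal S(\Sigma)\otimes\mathcal S(\Sigma')\cong\Q$, and so $\dim\mathcal S(\Sigma)=1$. Hence a sphere as in the second statement is not invertible, and Theorem \ref{spheres}(2) applies. Finally, a map from $\Sigma$ to a surface lifts, with the same critical points, to the universal cover of that surface, which embeds in $S^2$.
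\end{proof}

\begin{thebibliography}{Maz}

\bibitem[AC]{AC} Alp\"oge and Claude, manuscript announcing an exotic 4--sphere, 2026; described in \cite{Wa}.

\bibitem[AF]{AF} D. Andrica and L. Funar, \emph{On smooth maps with finitely many critical points}, J. London Math. Soc. (2) \textbf{69} (2004).

\bibitem[AP]{AP} A. Akhmedov and B. D. Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53} (1999).

\bibitem[EF]{EF} J. B. Etnyre and T. Fuller, \emph{Realizing 4-manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006).

\bibitem[Fu]{Fu} L. Funar, \emph{Singular fibrations over surfaces}, arXiv preprint, 2022.

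\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds. III}, J. Differential Geom. \textbf{26} (1987).

\bibitem[GK]{GK} D. T. Gay and R. Kirby, \emph{Constructing Lefschetz-type fibrations on four-manifolds}, Geom. Topol. \textbf{11} (2007).

\bibitem[Gl]{Gl} H. Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962).

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[Iw1]{Iw1} Z. Iwase, \emph{Good torus fibrations with twin singular fibers}, Japan. J. Math. \textbf{10} (1984).

\bibitem[Iw2]{Iw2} Z. Iwase, \emph{Dehn-surgery along a torus $T^2$-knot}, Pacific J. Math. \textbf{133} (1988).

\bibitem[Ki]{Ki} H. C. King, \emph{Topological type of isolated critical points}, Ann. of Math. (2) \textbf{107} (1978).

\bibitem[La]{La} K. Larson, \emph{Surgery on tori in the 4--sphere}, arXiv:1502.06834.

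\bibitem[Lo]{Lo} E. Looijenga, \emph{A note on polynomial isolated singularities}, Indag. Math. \textbf{33} (1971).

\bibitem[Mat]{Mat} Y. Matsumoto, \emph{On 4-manifolds fibered by tori}, Proc. Japan Acad. Ser. A \textbf{58} (1982).

\bibitem[Maz]{Maz} B. Mazur, \emph{On embeddings of spheres}, Bull. Amer. Math. Soc. \textbf{65} (1959).

\bibitem[MN]{MN} C. Manolescu and I. Neithalath, \emph{Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. \textbf{788} (2022).

\bibitem[Mo]{Mo} J. M. Montesinos, \emph{On twins in the four-sphere. I}, Quart. J. Math. Oxford (2) \textbf{34} (1983).

\bibitem[MT]{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. 3, Amer. Math. Soc., 2007.

\bibitem[Op]{Op} OpenAI, manuscripts announcing exotic 4--spheres detected by skein lasagna modules, 2026; described in \cite{AP} and \cite{Wa}.

\bibitem[Pao]{Pao} P. S. Pao, \emph{The topological structure of 4-manifolds with effective torus actions. I}, Trans. Amer. Math. Soc. \textbf{227} (1977).

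\bibitem[Sm]{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem[Wa]{Wa} Z. Wang, \emph{Finite type invariants of exotic four spheres and string links}, arXiv:2612.44730.

\end{thebibliography}

\end{document}
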